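\documentclass[10pt]{article}
\usepackage{amsfonts,a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\gp}{{\mathfrak p}}
\newcommand{\Bcal}{{\mathcal B}}
\newcommand{\Kcal}{{\mathcal K}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ncal}{{\mathcal N}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\Ucal}{{\mathcal U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Pic}{\operatorname{Pic}}
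\newcommand{\Kb}{\overline K}

\title{Sharp regulator bounds in the tubular Baker method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The tubular version of Baker's method bounds the height of $S$-integral points on certain varieties by a little more than the regulator $R_S$, provided the variety carries suitable units. We replace this bound by $(C^{|S|}R_S)^{1/\kappa}$, where $C$ does not depend on the number field and $\kappa$ counts the available units. The units are no longer indispensable: numerically trivial divisors can be used instead, and each counts for one half in $\kappa$. The exponent $1/\kappa$ is attained for every integer $\kappa\geq1$. The proof does not use lower bounds for linear forms in logarithms.
\end{abstract}

\section{Introduction}

Baker's method bounds the height of integral points on an affine variety by means of its units, that is, its invertible regular functions. This principle was formulated for curves by Bilu \cite{Bilu} and in every dimension by Levin \cite{Levin14}, and Le Fourn \cite{LF} combined it with Runge's method. We are interested here in two questions about Le Fourn's theorem: how the bound really depends on the regulator, and whether the units are needed. We first fix the setting.

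Let $K$ be a number field and $L$ a varying finite extension of $K$, with degree $d$ over $\Q$ and class number $h_L$. We consider finite sets of places $M_L^\infty\subset S'\subset S$ of $L$, where $M_L^\infty$ is the set of archimedean places. We write $s=|S|$, $R_S$ for the regulator of $\Ocal_{L,S}^*$, and $P_{S'}$ for the largest norm of a prime in $S'$ (or $1$ if there is none). We put $\log^*x=\max(1,\log x)$.

Let $X$ be a smooth projective geometrically irreducible variety of positive dimension over $K$. Let $D_1,\dots,D_n$ be ample effective divisors on $X$, $D$ the union of their supports, $h_D$ a height relative to $D$, and $Y$ a closed subset of $X$. Integral points are taken on a fixed projective model of $X$. As in \cite{LF}, we assume that the following two integers exist.
\begin{itemize}
\item $m_\Bcal$ is the least integer such that any $m_\Bcal$ of the $D_i$ have finite intersection. The union of these intersections is a finite set $T\subset X(\Kb)$. We assume $T\neq\emptyset$, the other case being covered by Runge's method.
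\item $m_Y$ is the least integer such that any $m_Y+1$ of the $D_i$ intersect inside $Y$.
\end{itemize}
The \emph{tubular condition} on $(L,S,S')$ is
\begin{equation}\label{eqtub}
(m_\Bcal-1)\,|S'|+m_Y\,|S\setminus S'|<n .
\end{equation}
A point $P\in T$ satisfies $(H)_P$ if there is a nonconstant $\phi_P\in K(X)$ with $\phi_P(P)=1$, whose divisor is supported in $D$ and avoids $P$. Suppose that all $P\in T$ satisfy $(H)_P$ and that \eqref{eqtub} holds with $S'=M_L^\infty$. The main theorem of \cite{LF} then gives
\begin{equation}\label{eqLF}
h_D(Q)\leq C\cdot C_1(d,s)\,h_LR_S\log^*(h_LR_S)
\end{equation}
for all $Q\in(X\setminus D)(\Ocal_{L,S})\cap(X\setminus Y)(\Ocal_{L,S'})$ at which no $\phi_P$ takes the value $1$. The function $C_1(d,s)$ grows faster than any exponential in $s$. A larger set $S'$ costs a factor of roughly $P_{S'}$.

For $P\in T$, let $\Ncal_P$ be the group of numerically trivial divisors on $X$ which are defined over $K$, supported in $D$, and avoid $P$. Let $\Ucal_P\subset\Ncal_P$ be the subgroup of principal divisors, and put
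\[
\kappa:=\min_{P\in T}\ \frac{\rk\Ucal_P+\rk\Ncal_P}{2}.
\]
The hypotheses $(H)_P$ imply $\kappa\geq1$. We will only need $\kappa>0$.

\begin{thm}\label{thmmain}
Assume $\kappa>0$ and fix an integer $s'\geq0$. There are a constant $C$ and a closed subset $Z\subsetneq X$, both effectively computable and independent of $(L,S,S')$, with the following property. If $(L,S,S')$ satisfies \eqref{eqtub} and $S'$ contains at most $s'$ finite places, then every $Q\in(X\setminus D)(\Ocal_{L,S})\cap(X\setminus Y)(\Ocal_{L,S'})$ outside $Z$ satisfies
\begin{equation}\label{eqmain}
h_D(Q)\leq\left(C^s\,\frac{P_{S'}}{\log^*P_{S'}}\,R_S\right)^{1/\kappa}.
\end{equation}
If every $P\in T$ satisfies $(H)_P$, then the same inequality with exponent $1$ in place of $1/\kappa$ holds for all these integral points $Q$ at which no $\phi_P$ takes the value $1$, whether or not $Q\in Z$.
\end{thm}

In particular, with the hypotheses and the exceptional set of \cite{LF}, the bound \eqref{eqLF} becomes $h_D(Q)\leq C^sR_S$. For curves, the theorem reads as follows.

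\begin{cor}\label{corcurves}
Let $X$ be a smooth projective curve over $K$, of any genus, and let $\phi\in K(X)$ have $n\geq3$ distinct poles, all defined over $K$. There is an effectively computable $C$ such that, whenever $S$ has fewer than $n$ finite places, every $Q\in X(L)$ with $\phi(Q)\in\Ocal_{L,S}$ satisfies
\[
h(\phi(Q))\leq(C^sR_S)^{\gamma},\qquad
\gamma=\begin{cases}
2/(n-2)&\text{in all cases},\\
2/(n-1)&\text{if every pole $P$ satisfies $(H)_P$},\\
1/(n-2)&\text{if all differences of poles are torsion in the Jacobian}.
\end{cases}
\]
For larger $S$, the same holds with $R_S$ multiplied by $p/\log^*p$, where $p$ is the $n$-th largest norm of a prime in $S$, and with $C$ depending also on the number of finite places of $S$.
\end{cor}

It is observed in \cite{LF} that a bound $o(R_S)$ would force the finiteness of the set of Mersenne primes. Letting the field vary gives an unconditional obstruction, for every integer $\kappa\geq1$.

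\begin{prop}\label{propsharp}
Let $n\geq3$, $X=\P^1_\Q$, $D=\{1,\dots,n-1,\infty\}$ and $Y=\emptyset$, so that $\kappa=n-2$. There are $c>0$ and points $Q\in(X\setminus D)(\Ocal_{L,S})$ of arbitrarily large height, with $[L:\Q]=n-1$ and a single finite place in $S$, such that $h_D(Q)\geq c\,R_S^{1/\kappa}$.
\end{prop}

\begin{rem}
Several points deserve comment.
\begin{itemize}
\item The condition $\kappa>0$ can be checked by counting. Suppose that $\dim X=e$, that the $D_i$ are in general position, and that their numerical classes span a group of rank $\rho$. Then $\rk\Ncal_P\geq n-e-\rho$, so Theorem \ref{thmmain} applies as soon as $n>e+\rho$, even if $X\setminus D$ has no nonconstant unit. For hypersurfaces in general position in $\P^e$, one has $\kappa\geq n-e-1$. Some hypothesis is needed, as $\P^1\setminus\{0,\infty\}$ shows.

\item To compute $C$ and $Z$, one needs equations for $X$, its model, the $D_i$ and $Y$, formulas for the heights, and bases of the groups $\Ucal_P$ and $\Ncal_P$.

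\item Other recent effective results include \cite{BajpaiBennett} on unit equations with few places, \cite{ML} on some cases of Siegel's theorem, and \cite{AV}, which combines Runge's method with linear forms in abelian logarithms.

\item Proofs of effective forms of Vojta's conjecture for points of bounded degree were announced in December 2026 (see \cite{OAI} and the account in \cite{Blow}). We have not examined them and do not use them. For fixed $d$, such statements lead to bounds linear in the logarithms of the discriminant of $L$ and of the primes in $S$. These are often much smaller than \eqref{eqmain}, and they include the qualitative effectivity contained in Corollary \ref{corcurves}. They concern bounded degree, however, whereas $C$ is independent of $d$ in Corollary \ref{corcurves} and in Theorems \ref{thmSunits} and \ref{thmapprox} below.

\item Optimality is claimed only for the exponent of $R_S$, in the sense of Proposition \ref{propsharp}. We do not know whether $C^s$ can be replaced by a constant, nor whether non-principal divisors deserve a weight larger than $1/2$. The dependence on $P_{S'}$ should not be optimal, in view of the subexponential $abc$ bounds of Zhang and Pasten (see \cite{Pasten}).
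\end{itemize}
\end{rem}

The method also allows coefficients in the $S$-unit equation.

\begin{thm}\label{thmSunits}
Let $\alpha,\beta\in L^*$ and $H=\max(1,h(\alpha),h(\beta))$, and let $x,y\in\Ocal_{L,S}^*$ satisfy $\alpha x+\beta y=1$.
\begin{itemize}
\item If $S$ has at most two finite places, then $\max(h(x),h(y))\leq C^sR_SH$, with $C$ absolute and effective.
\item In general, $\max(h(x),h(y))\leq C^s\,(P'_S/\log^*P'_S)\,R_SH$. Here $P'_S$ is the third largest norm of a prime in $S$, and $C$ is effective and depends only on the number of finite places of $S$.
\end{itemize}
\end{thm}

The first bound should be compared with $c(d,s)R_S\log^*(R_S)H$, obtained in \cite{LF} from the estimates of \cite{GyoryYu}. We refer to \cite{Gyory,GyoryLF} for the later refinements.

The proof uses the box principle to produce a single $S$-unit $z\neq1$, which is close to $1$ wherever $Q$ is close to $P$, and whose absolute values follow the local heights of $Q$ along a small real combination of elements of $\Ncal_P$. An interpolation determinant then shows that no such unit exists. The use of the geometry of numbers to manufacture an auxiliary number close to $1$ is due to Bombieri \cite{Bombieri}; see also \cite{BombieriCohen,BiluBugeaud,CDT}. The determinant is in the style of Laurent \cite{Laurent}. That several simultaneous approximations save a root in the final bound is familiar from linear forms in logarithms \cite{Loxton}, and the way \eqref{eqtub} is exploited comes from \cite{Levin14,LF}.

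Section 2 collects the standard tools. Section 3 proves an approximation theorem, from which Theorem \ref{thmmain} is deduced in section 4. The remaining statements are proved in section 5.

\section{Reminders on local heights and regulators}

For a place $w$ of a number field $F$, the absolute value $|\cdot|_w$ extends the usual or the $p$-adic one on $\Q$, and $\C_w$ is the completion of an algebraic closure of $F_w$. We write $n_w$ for the local degree and $\delta_w=n_w/[F:\Q]$. The sums $\sum_w\delta_w(\cdots)$ below do not change when $F$ is enlarged.

\subsection{Local heights}

An \emph{$M_K$-constant} is a family $(c_v)_{v\in M_K}$ of nonnegative reals, almost all zero. We put $c_w=c_v$ for $w|v$, and $O_{M_K}(1)$ denotes a quantity bounded in absolute value by such a $c_w$. The sum $\sum_{w\in M_F}\delta_wc_w$ does not depend on $F\supset K$, which is why our constants are uniform in the field. Unnumbered constants $C$ and $c_w$ may change from line to line. They never depend on $L$, $S$ or $Q$.

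Fix a projective embedding of $X$, and let $h_X\geq1$ be the associated Weil height plus $1$. For a divisor $E$, we denote by $h_{E,w}$ a Weil function and by $h_E=\sum_w\delta_wh_{E,w}$ the global height. For a closed subset $V$, we denote by $h_{V,w}\geq0$ a local height, with $h_{\emptyset,w}=0$. The following facts are standard, and their constants are effective; see \cite{Silverman}, \cite[Chapter 2]{BG} and \cite[section 2]{LF}.

\begin{prop}\label{proploc}
The following hold wherever the terms are defined.

$(a)$ If $\bigcap_{i\in I}\Supp D_i\subset V$, then $\min_{i\in I}h_{D_i,w}\leq C\,h_{V,w}+O_{M_K}(1)$. If $\Supp E\subset V$, then $|h_{E,w}|\leq C\,h_{V,w}+O_{M_K}(1)$.

$(b)$ Over a field of definition of the points of $T$, one has $h_{T,w}=\sum_{P\in T}h_{P,w}+O_{M_K}(1)$.

$(c)$ One has $\sum_w\delta_wh_{V,w}\leq C\,h_X$. If $E$ is ample, then $h_X\leq C\,h_E+O(1)$.

$(d)$ One has $h_{V,w}(Q)=O_{M_K}(1)$ at the finite places $w$ where $Q$ is integral with respect to $V$.

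$(e)$ On a projective variety, an isomorphism between two line bundles metrised by Weil functions has logarithmic norm $O_{M_K}(1)$.
\end{prop}

\subsection{Regulators}

The regulator $R_S$ is the covolume of the image of $\Ocal_{L,S}^*$ under $z\mapsto(n_v\log|z|_v)_{v\in S}$, after one coordinate has been omitted. Let $\gp\in S$ be a finite place. A fundamental system of $(S\setminus\{\gp\})$-units extends by one element to a fundamental system of $S$-units, and expanding the determinant along the coordinate $\gp$ gives
\begin{equation}\label{eqregp}
R_S\geq R_{S\setminus\{\gp\}}\log N(\gp).
\end{equation}
By Friedman \cite{Friedman}, the regulator of any number field is at least $0.2$. With \eqref{eqregp}, this gives the first of the two inequalities
\begin{equation}\label{eqreglow}
R_S\geq8^{-s},\qquad d\leq2s,
\end{equation}
and the second holds because $S\supset M_L^\infty$.

\section{An approximation theorem}

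In this section we fix a point $P\in X(\Kb)$ and $k\geq1$ linearly independent divisors $E_1,\dots,E_k$ on $X$. They are defined over $K$, numerically trivial, and avoid $P$. The first $k_0$ of them are principal, where $0\leq k_0\leq k$.

\begin{thm}\label{thmapprox}
For every $\varepsilon>0$, there are an effectively computable constant $C$ and an effectively computable closed subset $Z\subsetneq X$ with the following property. Given $(L,S)$, let either $\Sigma=M_L^\infty$ and $N=1$, or $\Sigma=\{\gp\}$ for a finite place $\gp\in S$ and $N=N(\gp)$. Let $Q\neq P$ be a point of $X(L)$ outside $Z$ and the supports of the $E_j$, and let $H\geq1$. Assume
\begin{equation}\label{eqhypapprox}
\sum_{v\notin S}\delta_v|h_{E_j,v}(Q)|\leq H\quad(1\leq j\leq k),\qquad
\sum_{w|\Sigma}\delta_wh_{P,w}(Q)\geq\varepsilon\,h_X(Q),
\end{equation}
where $w$ runs through the places above $\Sigma$ of a finite extension of $L$ over which $P$ is defined. Then
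\begin{equation}\label{eqapprox}
\left(\frac{h_X(Q)}{H}\right)^{(k+k_0)/2}\leq C^s\,\frac{N}{\log^*N}\,R_S .
\end{equation}
If $k=k_0=1$ and $E_1=\operatorname{div}\phi$ with $\phi(P)=1$, the condition $Q\notin Z$ can be replaced by $\phi(Q)\neq1$.
\end{thm}

For $t\in\R^k$ we put $E_t=\sum_jt_jE_j$ and $h_{E_t,w}=\sum_jt_jh_{E_j,w}$, as well as
\[
|t|=\max_j|t_j|,\qquad |t|'=\max_{j>k_0}|t_j|\quad(\text{with }|t|'=0\text{ if }k_0=k).
\]

\subsection{Substitutes for units}

A numerically trivial divisor has a nonzero multiple which is algebraically trivial \cite{Matsusaka}. Replacing the $E_j$ by multiples only changes $H$ by a constant factor, so we assume that they are algebraically trivial.

Let $\pi:X\to A$ be the Albanese map with $\pi(P)=0$. Embed $A$ in some $\P^r$ by a symmetric very ample line bundle $\Lcal$, in such a way that the first coordinate does not vanish at $0$. This coordinate cuts out on $X$ an effective divisor $\Theta$ avoiding $P$. For $a\in A$, let $\tau_a$ be the translation by $a$ and $\Lcal_a=\pi^*\tau_a^*\Lcal$. The maps $a\mapsto\tau_a^*\Lcal\otimes\Lcal^{-1}$ from $A$ to $\Pic^0(A)$ and $\pi^*:\Pic^0(A)\to\Pic^0(X)$ are surjective. Hence there are $a_1,\dots,a_k\in A(\Kb)$ with
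\[
\Lcal_{a_j}\simeq\Ocal(E_j+\Theta),\qquad a_j=0\ \text{ for }j\leq k_0 .
\]
We fix a finite extension $K'$ of $K$ over which $P$ and all these objects are defined. Only the properties just listed will be used, and not the universal property of $A$. They can be verified on equations, so suitable data can be found by exhaustive search.

Let $\hat h$ be the N\'eron--Tate height of $\Lcal$, which is a nonnegative quadratic form. We have $h_{E_j}(Q)=\hat h(\pi(Q)+a_j)-\hat h(\pi(Q))+O(1)$, so the Cauchy--Schwarz inequality gives N\'eron's estimate
\begin{equation}\label{eqNeron}
\Big|\sum_w\delta_wh_{E_t,w}(Q)\Big|\leq C\left(|t|+|t|'\sqrt{h_X(Q)}\right).
\end{equation}

If all the $E_j$ are principal, the functions of the next lemma can be taken to be monomials in the corresponding units.

\begin{lem}\label{lemfunctions}
For each $m\in\Z^k$, there are functions $g_{m,0},\dots,g_{m,r}\in K'(X)$ which are global sections of $\Ocal(E_m+\Theta)$ and generate it. Moreover, $G_{m,w}:=\max_i|g_{m,i}(P)|_w$ satisfies
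\begin{equation}\label{eqGm}
\sum_w\delta_w\log G_{m,w}\leq C\,(1+|m|'^{\,2}),
\end{equation}
and for all $x\in X(\C_w)$ outside the supports of $\Theta$ and the $E_j$,
\begin{equation}\label{eqgm}
\log|g_{m,i}(x)|_w\leq h_{E_m,w}(x)+h_{\Theta,w}(x)+\log G_{m,w}+(1+|m|)\,c_w .
\end{equation}
The constant $C$ and the $M_K$-constant $(c_w)$ do not depend on $m$.
\end{lem}

\begin{proof}
Put $a(m)=\sum_jm_ja_j$. By the theorem of the square, there is an isomorphism $\Lcal_{a(m)}\to\Ocal(E_m+\Theta)$ over $K'$. Let the $g_{m,i}$ be the images of the coordinates of $\P^r$. They generate the sheaf, they are regular at $P$, and their values at $P$ are homogeneous coordinates of $a(m)$. The left side of \eqref{eqGm} is therefore $\hat h(a(m))+O(1)$, which proves \eqref{eqGm}.

Give $\Lcal$ the metric for which the largest coordinate has norm $1$. The logarithmic norm of our isomorphism at $x$ is then
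\[
\psi_{m,w}(x)=\log\max_i|g_{m,i}(x)|_w-h_{E_m,w}(x)-h_{\Theta,w}(x).
\]
Let $\sigma:X\times A\to A$ be the map $(x,y)\mapsto\pi(x)+y$, and put $\Mcal_j=\tau_{a_j}^*\Lcal\otimes\Lcal^{-1}$. Since $\Mcal_j\in\Pic^0(A)$, we have $\sigma^*\Mcal_j\simeq p_1^*\pi^*\Mcal_j\otimes p_2^*\Mcal_j$ \cite[\S8]{Mumford}. This gives a fixed isomorphism
\[
\sigma^*\tau_{a_j}^*\Lcal\simeq\sigma^*\Lcal\otimes p_1^*\Ocal(E_j)\otimes p_2^*\Mcal_j
\]
on $X\times A$, whose logarithmic norm is $O_{M_K}(1)$ by Proposition \ref{proploc} $(e)$. On $X\times\{a(m)\}$, the last factor is a constant line. We thus obtain an isomorphism $\Lcal_{a(m)+a_j}\to\Lcal_{a(m)}\otimes\Ocal(E_j)$ whose logarithmic norm varies by at most $c_w$ on $X(\C_w)$, with $c_w$ independent of $m$.

If $m^+$ is obtained from $m$ by adding $1$ to $m_j$, then $\psi_{m^+,w}-\psi_{m,w}$ is the logarithmic norm of another isomorphism between the same two bundles. The two isomorphisms differ by a scalar, so this difference also varies by at most $c_w$. By induction, $|\psi_{m,w}(x)-\psi_{m,w}(P)|\leq(1+|m|)c_w$. Finally $|\psi_{m,w}(P)-\log G_{m,w}|\leq(1+|m|)c_w$, because $P$ is a fixed point outside the supports. This proves \eqref{eqgm}.
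\end{proof}

For $Q$ outside the supports of $\Theta$ and the $E_j$, put
\[
\xi_w(Q)=|h_{\Theta,w}(Q)|+\sum_j|h_{E_j,w}(Q)|.
\]
By Proposition \ref{proploc} $(a)$ and $(c)$, there is $C_0\geq1$ with
\begin{equation}\label{eqC0}
\sum_w\delta_w\xi_w(Q)\leq C_0\,h_X(Q).
\end{equation}
We now fix the integer $\omega=\lceil4C_0/\varepsilon\rceil$, and let $\nu$ be the number of monomials of degree less than $\omega$ in $e=\dim X$ variables. All later constants may depend on $\omega$.

Choose local parameters $u_1,\dots,u_e\in K'(X)$ at $P$. For each place $w$, they identify a neighbourhood $\Omega_w$ of $P$ in $X(\C_w)$ analytically with an open polydisc of some radius $r_w\leq1$. For almost all $w$, Hensel's lemma allows us to take $r_w=1$, with $\Omega_w$ the residue class of $P$. We shrink the finitely many other radii so that $\Omega_w$ avoids the supports of $\Theta$ and the $E_j$, and so that $\xi_w=O_{M_K}(1)$ on $\Omega_w$. Define
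\[
\lambda_w(Q)=\log\frac{r_w}{\max_i|u_i(Q)|_w}\ \text{ if }Q\in\Omega_w,\qquad\lambda_w(Q)=0\ \text{ otherwise}.
\]
Then $\lambda_w=h_{P,w}+O_{M_K}(1)$. As soon as $h_X(Q)$ exceeds a constant, the second inequality of \eqref{eqhypapprox} therefore implies
\begin{equation}\label{eqclose}
\omega\sum_{w|\Sigma}\delta_w\lambda_w(Q)\geq2C_0\,h_X(Q).
\end{equation}
Such a point $Q$ lies in some $\Omega_w$, so it is not in $\Supp\Theta$.

Let $g=\sum_\mu\gamma_\mu u^\mu$, with $\gamma_\mu\in K'$, be the Taylor expansion of one of the $g_{m,i}$. By \eqref{eqgm}, $|g|_w\leq G_{m,w}\exp((1+|m|)c_w)$ on $\Omega_w$. After enlarging $c_w$, Cauchy's inequalities and the Schwarz lemma give
\begin{align}
|\gamma_\mu|_w&\leq G_{m,w}\exp\big((1+|m|)c_w\big)&&(\deg\mu<\omega),\label{eqCauchy}\\
\Big|g(Q)-\sum_{\deg\mu<\omega}\gamma_\mu u(Q)^\mu\Big|_w&\leq G_{m,w}\exp\big((1+|m|)c_w-\omega\lambda_w(Q)\big)&&(Q\in\Omega_w).\label{eqSchwarz}
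\end{align}

\subsection{The exceptional set}

The set $Z$ comes from an argument of Runge type.

\begin{lem}\label{lemRunge}
There are an effective $c_0>0$ and an effective closed subset $Z\subsetneq X$ such that every $Q\notin Z$ of large enough height satisfying \eqref{eqclose} also satisfies
\begin{equation}\label{eqnondeg}
\sum_w\delta_w|h_{E_t,w}(Q)|\geq c_0\,|t|\,h_X(Q)\qquad\text{for all }t\in\R^k .
\end{equation}
If $k=1$ and $E_1=\operatorname{div}\phi$ with $\phi(P)=1$, the condition $Q\notin Z$ can be replaced by $\phi(Q)\neq1$.
\end{lem}

\begin{proof}
We may assume $|t|=1$. The $E_j$ being linearly independent, some prime divisor $\Gamma$ has a coefficient in $E_t$ whose absolute value is at least a positive constant. For $0\leq l\leq\nu$, choose $m^{(l)}\in\Z^k$ with $|m^{(l)}-lb_0t|\leq1$. If the constant $b_0$ is large enough, the coefficients of $\Gamma$ in the divisors $E_{m^{(l)}}+\Theta$ are pairwise distinct. For each $l$, pick a function $g_{m^{(l)},i}$ which generates $\Ocal(E_{m^{(l)}}+\Theta)$ at the generic point of $\Gamma$. These $\nu+1$ functions have distinct orders along $\Gamma$, so they are linearly independent. Hence some nonzero linear combination $f$ of them vanishes to order at least $\omega$ at $P$.

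Since $|m^{(l)}|\leq\nu b_0+1$, we can take $f$ from a finite computable list independent of $t$. Let $Z$ be the union of the supports of the divisors of these functions, of the $E_j$, and of their conjugates over $K$. For $Q\notin Z$ and every $w$,
\[
\log|f(Q)|_w\leq-\omega\lambda_w(Q)+\xi_w(Q)+\nu b_0|h_{E_t,w}(Q)|+O_{M_K}(1).
\]
Indeed, this follows from the Schwarz lemma if $Q\in\Omega_w$, and from \eqref{eqgm} otherwise. The product formula, \eqref{eqC0} and \eqref{eqclose} now give
\[
\nu b_0\sum_w\delta_w|h_{E_t,w}(Q)|\geq C_0h_X(Q)-O(1),
\]
which proves \eqref{eqnondeg}.

In the last case of the statement, we have $\log|\phi(Q)-1|_w\leq-\lambda_w(Q)+|h_{E_1,w}(Q)|+O_{M_K}(1)$ for every $w$. We apply the product formula to $\phi(Q)-1$ and use \eqref{eqclose}.
\end{proof}

\subsection{An interpolation determinant}

The next inequality holds for all algebraic points, with no integrality assumption. What matters is that the coefficient $C_0$ of $h_X(Q)$ was fixed before $\omega$.

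\begin{prop}\label{propdet}
There is an effective constant $C_1$ with the following property. Let $F\supset K'$ be a number field and $Q\neq P$ a point of $X(F)$ outside the supports of $\Theta$ and the $E_j$. Let $z\in F\setminus\{0,1\}$, let $t\in\R^k$ satisfy $|t|\leq1/(2\nu)$, and let $J\geq1$ be an integer. Put
\[
\eta_w=\big|\log|z|_w+h_{E_t,w}(Q)\big|,\qquad\eta=\sum_w\delta_w\eta_w,\qquad
\theta_w=\min\Big(\omega\lambda_w(Q),\ J\log^+\frac1{|z-1|_w}\Big).
\]
Then
\[
\sum_w\delta_w\theta_w\leq C_0\,h_X(Q)+C_1\left(J+J\eta+J^2|t|'^{\,2}\right).
\]
\end{prop}

\begin{proof}
For each $m\in\Z^k$, let $g_m=\sum_\mu\gamma_{m,\mu}u^\mu$ be one of the $g_{m,i}$ with $g_m(Q)\neq0$. Put $B=(3\nu+1)J$. We form a matrix whose rows are indexed by the pairs $(b,m)\in\Z\times\Z^k$ with $0\leq b\leq B$ and $|m-bt|\leq1$. Its columns are of two kinds, with entries
\[
\text{(I)}\quad\binom bi\gamma_{m,\mu}\quad(0\leq i<2J,\ \deg\mu<\omega),\qquad\qquad
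\text{(II)}\quad\binom bjz^bg_m(Q)\quad(0\leq j<J).
\]

\emph{Step 1: the columns (II) are linearly independent modulo the columns (I).} Suppose not. Then there are a polynomial $U\neq0$ of degree less than $J$ and polynomials $U_\mu$ of degree less than $2J$ such that, on every row,
\begin{equation}\label{eqrelation}
z^bU(b)\,g_m(Q)=\sum_\mu\gamma_{m,\mu}U_\mu(b).
\end{equation}
Let $V_1,\dots,V_q$, with $q\leq\nu$, be a basis of the span of the $U_\mu$, made of monic polynomials with distinct degrees $d_1,\dots,d_q$. Consider
\[
W(x)=\det\big(z^iU(x+i),\,V_1(x+i),\,\dots,\,V_q(x+i)\big)_{0\leq i\leq q},
\]
a polynomial of degree less than $(2\nu+1)J$.

Let $b$ be an integer with $0\leq b\leq B-\nu$, and choose $m$ with $|m-bt|\leq1/2$. Since $\nu|t|\leq1/2$, all the pairs $(b+i,m)$ with $0\leq i\leq q$ are rows. As they share the same $m$ and $z^bg_m(Q)\neq0$, relation \eqref{eqrelation} shows that $W(b)=0$. Thus $W$ has more roots than its degree, and $W=0$.

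On the other hand, replace the $i$-th row of this determinant by the $i$-th iterated difference of the rows. The first entry becomes a polynomial of degree exactly $\deg U$, since its leading coefficient is $(z-1)^i$ times that of $U$. The other entries become the $i$-th finite differences of the $V_l$, which have degree at most $d_l-i$, with coefficient $d_l(d_l-1)\cdots(d_l-i+1)$ in that degree. Expand along the first column. The cofactor of row $i$ has degree at most $\sum_ld_l-\binom{q+1}2+i$. For $i=q$ equality holds, the relevant coefficient being, up to sign, the Vandermonde determinant of the $d_l$. The term $i=q$ therefore has larger degree than all the others, and $W\neq0$. This contradiction ends Step 1.

We now keep a basis of the span of the columns (I), chosen among them, together with all the columns (II). By Step 1, a suitable choice of rows gives a square matrix of size at most $(2\nu+1)J$ with determinant $\Delta\in F^*$.

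\emph{Step 2: local estimates.} On every row we have $b\leq B$ and $|m|\leq B+1$, and the binomial coefficients are integers at most $2^B$. By \eqref{eqCauchy}, the entries (I) of the row $(b,m)$ have absolute value at most $G_{m,w}\exp(c_wJ)$. Since $|m-bt|\leq1$, we also have
\[
b\log|z|_w+h_{E_m,w}(Q)+h_{\Theta,w}(Q)\leq B\eta_w+\xi_w(Q).
\]
By \eqref{eqgm}, the entries (II) thus have absolute value at most $G_{m,w}\exp(c_wJ+B\eta_w+\xi_w(Q))$.

Suppose now that $\theta_w>0$, so that $Q\in\Omega_w$ and $|z-1|_w<1$. We use the identity
\[
\binom bjz^b=z^j\sum_{i\geq j}\binom ij(z-1)^{i-j}\binom bi .
\]
As $j<J$ and $\sum_i\binom ij\binom bi\leq3^B$, the terms with $i<2J$ contribute at most $\exp(c_wJ)$, and the others at most $\exp(c_wJ)|z-1|_w^J$. Multiply the sum of the terms with $i<2J$ by $\sum_{\deg\mu<\omega}\gamma_{m,\mu}u(Q)^\mu$. The result is a linear combination of the columns (I), with coefficients independent of the row, so we can subtract it from the $j$-th column (II) without changing $\Delta$. By \eqref{eqCauchy} and \eqref{eqSchwarz}, the new entries of that column have absolute value at most $G_{m,w}\exp(c_wJ-\theta_w)$.

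There are $J$ columns (II), and the logarithm of the number of terms in the determinant is $O(J^2)$. At every place $w$, we therefore obtain
\[
\log|\Delta|_w\leq\sum_{(b,m)}\log G_{m,w}+c_wJ^2+J\big(B\eta_w+\xi_w(Q)-\theta_w\big),
\]
the sum being over the selected rows.

\emph{Step 3: the product formula.} On each row $|m|'\leq B|t|'+1$. We multiply the last inequality by $\delta_w$, sum over $w$, and use \eqref{eqGm} and \eqref{eqC0}. This gives
\[
0\leq CJ\big(1+J^2|t|'^{\,2}\big)+CJ^2+J\Big(B\eta+C_0h_X(Q)-\sum_w\delta_w\theta_w\Big),
\]
and it remains to divide by $J$.
\end{proof}

\subsection{The auxiliary unit and the proof of Theorem \ref{thmapprox}}

Take $Z$ as in Lemma \ref{lemRunge}. We write $h=h_X(Q)$ and $F=LK'$, and reserve $v$ for places of $L$ and $w$ for places of $F$. Put
\[
M=\max(C_4s,\log N),
\]
where $C_4\geq1$ will be chosen below, in terms of constants $C_0,\dots,C_3$ which do not depend on it.

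By \eqref{eqreglow}, inequality \eqref{eqapprox} is clear if $h\leq H$ or if $h$ is bounded by a constant. It is also clear if $h\leq M$, because $M^k\leq C^sN/\log^*N$. We may therefore assume that $h\geq\max(H,M)$ and that \eqref{eqclose} and \eqref{eqnondeg} hold.

\emph{The required precision.} For $w|v$ we have $n_v\leq d\,[K':K]\,\delta_w$. By Proposition \ref{proploc} $(c)$, there is thus $C_2\geq1$ with $\omega\sum_vn_v\max_{w|v}\lambda_w(Q)\leq C_2dh$. Define
\[
J=\left\lceil\frac{C_2dh}M\right\rceil,\qquad
\Lambda_v=\frac\omega J\max_{w|v}\lambda_w(Q)\ \ (v\in\Sigma),\qquad\Lambda_v=0\ \ (v\notin\Sigma).
\]
Then
\begin{equation}\label{eqJ}
\sum_vn_v\Lambda_v\leq M,\qquad J\leq\frac{2C_2}{C_4}\cdot\frac ds\cdot h .
\end{equation}
We look for a unit $z$ with $|z-1|_v\leq\exp(-\Lambda_v)$ whenever $\Lambda_v>0$. If $\Sigma=\{\gp\}$, note that $\Lambda_\gp>0$ by \eqref{eqclose}.

\emph{The targets.} Let $S_0=S$ if $\Sigma=M_L^\infty$, and $S_0=S\setminus\{\gp\}$ otherwise. For $t\in\R^k$, define $y(t)\in\R^{S_0}$ by
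\[
y_v(t)=-n_vh_{E_t,v}(Q)\ \text{ if }\Lambda_v=0,\qquad y_v(t)=0\ \text{ if }\Lambda_v>0.
\]
We only consider vectors $t$ such that
\begin{equation}\label{eqrange}
|t_j|\leq\frac1{2\nu H}\quad(j\leq k_0),\qquad|t_j|\leq\frac1{2\nu\sqrt{hH}}\quad(j>k_0).
\end{equation}
They satisfy $|t|\leq1/(2\nu H)$ and $|t|'\leq h^{-1/2}$. If $\Lambda_v>0$, then $Q\in\Omega_w$ for some $w|v$, so that $h_{E_j,v}(Q)=O_{M_K}(1)$. Together with the first part of \eqref{eqhypapprox}, this gives
\begin{equation}\label{eqomitted}
\sum_{v\notin S\text{ or }\Lambda_v>0}\delta_v|h_{E_t,v}(Q)|\leq C .
\end{equation}
By \eqref{eqNeron}, it follows that $|\sum_{v\in S_0}y_v(t)|\leq Cd$.

\emph{The boxes.} We define a compact abelian group $\Kcal$, a homomorphism $\chi:\Ocal_{L,S_0}^*\to\Kcal$ and a subset $\Kcal_0\subset\Kcal$. Put $\rho_v=\frac14\exp(-\Lambda_v)$ for $v\in S_0$.
\begin{itemize}
\item If $\Sigma=M_L^\infty$, then $\Kcal$ is the product over $v\in M_L^\infty$ of the groups $\{x\in L_v:|x|_v=1\}$, and $\chi(z)=(z/|z|_v)_v$. The set $\Kcal_0$ is the product of $\{1\}$ at the real places and of an arc of length $\rho_v$ at the complex places.
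\item If $\Sigma=\{\gp\}$, then $\Kcal=(\Ocal_L/\gp^l)^*$ with $l=\lceil M/\log N\rceil$, the map $\chi$ is reduction, and $\Kcal_0=\{1\}$. Either $l=1$ or $M=C_4s$, so $|\Kcal|\leq N\exp(C_4s)$.
\end{itemize}
Give $\R^{S_0}\times\Kcal$ the product of the Lebesgue measure and the Haar probability measure. In both cases, using \eqref{eqJ} in the first, the box $\Pi=\prod_{v\in S_0}[0,\rho_v]\times\Kcal_0$ satisfies
\begin{equation}\label{eqvol}
\operatorname{vol}\Pi\geq(32\pi)^{-s}\exp(-C_4s)\,N^{-1}.
\end{equation}

Write $\iota(z)=((n_v\log|z|_v)_{v\in S_0},\chi(z))$, and use additive notation in $\R^{S_0}\times\Kcal$. Suppose that $z\in\Ocal_{L,S_0}^*$ and a vector $t$ in the range \eqref{eqrange} satisfy
\begin{equation}\label{eqcollision}
\iota(z)-y(t)\in\Pi-\Pi .
\end{equation}
Then $|z-1|_v\leq\exp(-\Lambda_v)$ whenever $\Lambda_v>0$. Indeed, at an archimedean place $z$ has a logarithm of modulus at most $2\rho_v$, and at $\gp$ we have $n_\gp\log|z-1|_\gp\leq-l\log N\leq-n_\gp\Lambda_\gp$. Furthermore, \eqref{eqomitted} and $d\leq2s$ give a constant $C_3$ with
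\begin{equation}\label{eqeta}
\eta:=\sum_v\delta_v\big|\log|z|_v+h_{E_t,v}(Q)\big|\leq\frac s{4d}+C\leq C_3\,\frac sd .
\end{equation}

\emph{The only solution of \eqref{eqcollision} has $z=1$.} Assume $z\neq1$ and apply Proposition \ref{propdet}. By the choice of $\Lambda_v$, we have $\theta_w=\omega\lambda_w(Q)$ for all $w$ above $\Sigma$. Hence \eqref{eqclose}, \eqref{eqJ}, \eqref{eqeta} and $d\leq2s$ give
\[
2C_0h\leq C_0h+C_1\left(\frac{2C_2(C_3+2)}{C_4}+\frac{16C_2^2}{C_4^2}\right)h .
\]
We fix $C_4$ so large that this is impossible. Thus $z=1$, and comparing \eqref{eqeta} with \eqref{eqnondeg} yields
\begin{equation}\label{eqsmallt}
|t|<\sigma_0:=\frac{2C_3s}{c_0h}.
\end{equation}

\emph{Counting.} Let $\Tcal$ be the set of $t\in\sigma_0\Z^k$ with nonnegative coordinates which satisfy \eqref{eqrange}. Then
\begin{equation}\label{eqcount}
|\Tcal|\geq(2\nu\sigma_0H)^{-k_0}\big(2\nu\sigma_0\sqrt{hH}\big)^{-(k-k_0)}=\left(\frac{c_0}{4\nu C_3s}\right)^k\left(\frac hH\right)^{(k+k_0)/2}.
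\end{equation}
We claim that the map $(t,\beta)\mapsto y(t)+\beta$ from $\Tcal\times\Pi$ to $(\R^{S_0}\times\Kcal)/\iota(\Ocal_{L,S_0}^*)$ is injective. If $(t_1,\beta_1)$ and $(t_2,\beta_2)$ have the same image, then $t_1-t_2$ lies in the range \eqref{eqrange} and satisfies \eqref{eqcollision} for some $z$. By the above, $z=1$, and $t_1=t_2$ by \eqref{eqsmallt}. Hence $\beta_1=\beta_2$.

All the sets $y(t)+\Pi$ lie in the slab where the sum of the real coordinates is at most $Cs$ in absolute value. The quotient of this slab by $\iota(\Ocal_{L,S_0}^*)$ has measure at most $2CsR_{S_0}$. Therefore
\[
|\Tcal|\cdot\operatorname{vol}\Pi\leq2Cs\,R_{S_0}.
\]
By \eqref{eqregp}, $R_{S_0}\leq2R_S/\log^*N$. Inserting \eqref{eqvol} and \eqref{eqcount}, and absorbing the powers of $s$ in $C^s$, we obtain \eqref{eqapprox}. \qed

\section{Proof of the main theorem}

We prove a slightly stronger statement, in which $Q$ is only required to be nearly integral.

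\begin{prop}\label{propalmost}
Keep the hypotheses of Theorem \ref{thmmain} on $X$ and $(L,S,S')$. There are $C$ and $Z$ as in that theorem such that, if $Q\in X(L)$ lies outside $D\cup Y\cup Z$ and $H\geq1$ satisfies
\begin{equation}\label{eqdefect}
\sum_{v\notin S}\delta_vh_{D,v}(Q)+\sum_{v\in S\setminus S'}\delta_vh_{Y,v}(Q)\leq H,
\end{equation}
then
\[
h_X(Q)\leq H\left(C^s\,\frac{P_{S'}}{\log^*P_{S'}}\,R_S\right)^{1/\kappa}.
\]
Under the hypotheses $(H)_P$, this also holds with exponent $1$ when the condition $Q\notin Z$ is replaced by $\phi_P(Q)\neq1$ for all $P\in T$.
\end{prop}

\begin{proof}
For each $v\in S$, order the indices $i$ by decreasing value of $h_{D_i,v}(Q)$. Let $I_v$ consist of the first $m_\Bcal-1$ indices if $v\in S'$, and of the first $m_Y$ indices if $v\in S\setminus S'$. By \eqref{eqtub}, some index $i$ belongs to no $I_v$. For every $v\in S$, the number $h_{D_i,v}(Q)$ is then the minimum of the $h_{D_j,v}(Q)$ over $j\in I_v\cup\{i\}$. Proposition \ref{proploc} $(a)$ gives
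\[
h_{D_i,v}(Q)\leq O_{M_K}(1)+C\cdot\begin{cases}
h_{T,v}(Q)&\text{if }v\in S',\\
h_{Y,v}(Q)&\text{if }v\in S\setminus S',\\
h_{D,v}(Q)&\text{if }v\notin S.
\end{cases}
\]
We sum over $v$. Since $D_i$ is ample, Proposition \ref{proploc} $(b)$ and $(c)$ give a constant $C_5$ with
\[
h_X(Q)\leq C_5\sum_{P\in T}\ \sum_{w|S'}\delta_wh_{P,w}(Q)+C_5H .
\]
If $h_X(Q)\leq2C_5H$, we are done by \eqref{eqreglow}. Otherwise, split $S'$ into $M_L^\infty$ and at most $s'$ singletons. For one of these pieces $\Sigma$ and one $P\in T$, we get
\[
\sum_{w|\Sigma}\delta_wh_{P,w}(Q)\geq\varepsilon\,h_X(Q),\qquad\varepsilon=\frac1{2C_5\,|T|\,(s'+1)} .
\]
The archimedean places have been kept together, so $\varepsilon$ does not depend on $d$ or $s$.

For each $P\in T$, fix in advance a basis $E_1,\dots,E_{k_0}$ of $\Ucal_P$, and complete it to a maximal independent family $E_1,\dots,E_k$ in $\Ncal_P$. Then $(k+k_0)/2\geq\kappa$. Let $Z$ be the union over $P\in T$ of the closed sets given by Theorem \ref{thmapprox} for these families and this $\varepsilon$. The $E_j$ are supported in $D$, so the first part of \eqref{eqhypapprox} holds with $CH$ in place of $H$. As $x/\log^*x$ is nondecreasing for $x\geq1$, inequality \eqref{eqapprox} gives the result.

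For the last assertion, we use instead the single divisor $E_1=\operatorname{div}\phi_P$ and the last assertion of Theorem \ref{thmapprox}.
\end{proof}

For the integral points of Theorem \ref{thmmain}, Proposition \ref{proploc} $(d)$ shows that \eqref{eqdefect} holds with a constant $H$. Since $h_D\leq C\,h_X$, Theorem \ref{thmmain} follows. \qed

\section{Applications to curves and to the $S$-unit equation}

On a curve, we take for $D_1,\dots,D_n$ distinct $K$-rational points, and $Y=\emptyset$. Then $m_\Bcal=m_Y=1$ and $T=D$, and \eqref{eqtub} reads $|S\setminus S'|<n$. We obtain $S'$ by removing from $S$ its $n-1$ finite places of largest norm, or all its finite places if there are fewer. The set $Z$ is finite and computable, so by \eqref{eqreglow} it can be discarded after enlarging $C$.

\begin{proof}[Proof of Corollary \ref{corcurves}]
Let the $D_i$ be the poles of $\phi$. The function $\log^+|\phi|_v$ is a Weil function for the polar divisor, so \eqref{eqdefect} holds with a constant $H$ when $\phi(Q)\in\Ocal_{L,S}$. The group $\Ncal_P$ consists of the divisors of degree zero supported on the $n-1$ poles other than $P$, and has rank $n-2$. In the three cases of the statement, $\Ucal_P$ has rank at least $0$, $1$ and $n-2$ respectively. Hence $1/\kappa\leq\gamma$, and Proposition \ref{propalmost} concludes.
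\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSunits}]
Take $X=\P^1_\Q$ and $D=\{0,1,\infty\}$, so that $\kappa=1$, and let $Q=\alpha x$. For $v\notin S$, we have $|Q|_v=|\alpha|_v$ and $|1-Q|_v=|\beta|_v$. The left side of \eqref{eqdefect} is therefore at most $2h(\alpha)+h(\beta)+O(1)$, and Proposition \ref{propalmost} bounds $h(\alpha x)$ as required. It remains to use $h(x)\leq h(\alpha x)+h(\alpha)$ and $h(y)\leq h(\alpha x)+h(\beta)+\log2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsharp}]
Let $l$ be a large integer coprime to $n-1$. Let $\zeta$ be a root of
\[
(x-1)(x-2)\cdots(x-(n-1))=2^{-l},
\]
and $L=\Q(\zeta)$. Every root has $2$-adic valuation $-l/(n-1)$. Hence $L$ has degree $n-1$, the prime $2$ is totally ramified in $L$, and $h(\zeta)\geq l\log2/(n-1)$. For $l$ large, the equation has a real root $\zeta_j$ near each $j\in\{1,\dots,n-1\}$, so $L$ is totally real. Let $S$ consist of the $n-1$ real places and the place above $2$. The group $\Ocal_{L,S}^*$ has rank $n-1$.

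The numbers $\zeta-i$ are $S$-integers whose product is an $S$-unit, so they are $S$-units. Thus $Q=\zeta$ belongs to $(X\setminus D)(\Ocal_{L,S})$. We have $\log|\zeta_j-i|=-l\log2+O(1)$ for $i=j$, and $\log|\zeta_j-i|=O(1)$ for $i\neq j$. The $\zeta-i$ are therefore multiplicatively independent, and generate a group $\Gamma$ of regulator $O(l^{n-1})$.

Since $2^{-l}$ is the product of the elements of a basis of $\Gamma$, the class of $2$ in $\Ocal_{L,S}^*/\{\pm1\}\Gamma$ has order $l$. It follows that $R_S=O(l^{n-2})$, whereas $h_D(Q)$ is at least a positive constant times $l$.
\end{proof}

\end{document}
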